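\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\MCG}{\operatorname{MCG}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pa}{\operatorname{Pa}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\bdy}{\partial}
\newcommand{\cut}{\backslash\backslash}

\title[Universal bounds on triangulation complexity]{Universal bounds on the triangulation complexity of fibred 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be the mapping torus of an orientation-preserving homeomorphism $\phi$ of a compact orientable surface $S$. When $S$ is closed and $\phi$ is pseudo-Anosov, Lackenby and Purcell showed that the least number of tetrahedra needed to triangulate $M$ is comparable to the translation length of $\phi$ in the mapping class group, with constants depending on $S$. We prove their conjectures that both hypotheses can be removed. For closed surfaces of positive genus, we also give bounds that do not depend on $S$. In particular, the fibration is carried by a layered triangulation whose size is within a universal factor of the minimum.
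\end{abstract}

\maketitle

\section{Introduction}

For a compact 3-manifold $M$, let $\Delta(M)$ denote its \emph{triangulation complexity}: the least number of tetrahedra from which $M$ can be built by identifying faces in pairs. Upper bounds on $\Delta(M)$ come from constructions, but lower bounds of the right order are known for only a few classes of manifolds.

This paper concerns the mapping torus $M_\phi$ of an orientation-preserving homeomorphism $\phi$ of a compact connected orientable surface $S$. There is an obvious way to triangulate $M_\phi$. One changes a triangulation of $S$ into its image under $\phi$ by elementary moves, and uses one tetrahedron for each move. We show that this method is essentially optimal for every $\phi$. When $S$ is closed, it loses at most a universal factor.

\subsection{Translation length and earlier results}
An isometry $h$ of a metric space $X$ has \emph{translation length} and \emph{stable translation length}
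\[ \ell_X(h)=\inf_{x\in X} d(x,hx), \qquad \overline{\ell}_X(h)=\lim_{n\to\infty} d(x,h^nx)/n. \]
Let $\MCG(S)$ be the mapping class group, in which homeomorphisms and isotopies need not fix $\bdy S$. For each $S$, we fix a word metric on $\MCG(S)$ and a connected thick part of Teichm\"uller space with its path metric. Our starting point is \cite[Theorem~1.3]{LP}.

\begin{theorem}[Lackenby--Purcell]\label{Thm:LP}
Suppose that $S$ is closed, of genus at least two, and that $\phi$ is pseudo-Anosov. Then $\Delta(M_\phi)$, $\ell_{\MCG(S)}(\phi)$, $\overline{\ell}_{\MCG(S)}(\phi)$ and the translation length of $\phi$ in the thick part of Teichm\"uller space agree up to factors that are bounded in terms of $S$.
\end{theorem}

The same authors determined the complexity of elliptic and sol manifolds up to a universal factor \cite{LP2}, and Jackson did so for Seifert fibred spaces with boundary \cite{Jackson}. Bertolotti and Frigerio proved linear growth for the powers of a Dehn twist of the torus \cite{BF}.

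Theorem~\ref{Thm:LP} has three limitations. The fibre must be closed, the monodromy must be pseudo-Anosov, and the constants depend on the genus. It is conjectured in \cite[Section~1.4]{LP} that the first two restrictions are unnecessary. The third matters because a single manifold can have fibres of arbitrarily large genus.

\subsection{Main results}
Let $S$ be closed. The \emph{Pachner graph} $\Pa(S)$ has a vertex for each isotopy class of triangulation of $S$, with no restriction on the number of vertices. Its edges are the 1-3, 2-2 and 3-1 Pachner moves. The subgraph spanned by the 1-vertex triangulations is denoted $\Tr(S)$. It is quasi-isometric to $\MCG(S)$.

A path in $\Pa(S)$ from $T$ to $\phi(T)$ can be continued periodically. If every simplex is eventually removed, then we obtain a triangulation of $M_\phi$ with one tetrahedron for each edge of the path. We call it \emph{layered}, by analogy with the ideal triangulations in \cite{Agol}, and we write $\Lambda(\phi)$ for the least size of such a triangulation. Details are in Section~\ref{Sec:Pachner}.

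\begin{theorem}\label{Thm:Universal}
There is a universal constant $C$ with the following property. For every closed orientable surface $S$ of genus $g\geq 1$ and every orientation-preserving homeomorphism $\phi$ of $S$,
\begin{enumerate}
\item $\Lambda(\phi)/C\leq \Delta(M_\phi)\leq \Lambda(\phi)$;
\item $\ell_{\Pa(S)}(\phi)/C\leq \Delta(M_\phi)\leq C\,(\ell_{\Pa(S)}(\phi)+g)$;
\item $\ell_{\Tr(S)}(\phi)/(Cg)\leq \Delta(M_\phi)\leq \ell_{\Tr(S)}(\phi)+32g$.
\end{enumerate}
\end{theorem}

The additive terms are of the right order, since the identity has translation length zero whereas $\Delta(S\times S^1)\geq b_1(S\times S^1)-1=2g$. For comparison with (3), the argument of \cite{LP} loses a factor of order $g^2$ in bounding the \emph{stable} translation length in a closely related graph. It then passes to the translation length using constants that are not explicit.

Our second theorem proves the two conjectures mentioned above.

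\begin{theorem}\label{Thm:General}
Let $S$ be a compact connected orientable surface with $\chi(S)<0$, possibly with boundary. Let $\phi$ be any orientation-preserving homeomorphism of $S$. Then the following agree up to factors that are bounded in terms of $S$:
\begin{enumerate}
\item $\Delta(M_\phi)$;
\item one plus the translation length of $\phi$ in the thick part of Teichm\"uller space;
\item $1+\ell_{\MCG(S)}(\phi)$;
\item $1+\overline{\ell}_{\MCG(S)}(\phi)$.
\end{enumerate}
If $\phi$ has infinite order in $\MCG(S)$, then the summands $1$ may be omitted.
\end{theorem}

The summand is needed for elements of finite order, whose stable translation length is zero.

\subsection{Applications}
Two consequences are immediate. The first compares different fibrations of one manifold, whatever their genera.

\begin{corollary}
Let $\phi$ and $\psi$ be orientation-preserving homeomorphisms of closed orientable surfaces of positive genus. If $M_\phi$ and $M_\psi$ are homeomorphic, then $\Lambda(\phi)\leq C\Lambda(\psi)$.
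\end{corollary}

The second extends \cite[Corollary~1.5]{LP} to Dehn twists, to other reducible maps, and to fibres with boundary. It holds because $\overline{\ell}(\phi^n)=n\overline{\ell}(\phi)$.

\begin{corollary}
For $S$ as in Theorem~\ref{Thm:General}, there is $k>0$ such that
\[ k\,n\,\Delta(M_\phi)\leq \Delta(M_{\phi^n})\leq n\,\Delta(M_\phi) \]
for all $n\geq 1$ and all $\phi\in\MCG(S)$ of infinite order.
\end{corollary}

\subsection{Further work}
For fibres with boundary, our constants still depend on $S$. A universal bound might follow from a version of Section~\ref{Sec:Normalising} for almost normal surfaces with boundary. We do not know whether the factor $g$ in Theorem~\ref{Thm:Universal}(3) is necessary, and we have not tried to evaluate $C$. The conjecture about Heegaard splittings in \cite{LP} is not addressed here.

\subsection{Outline of proof}
Suppose that $M_\phi$ is closed and has a triangulation with $t$ tetrahedra. The main task is to sweep a triangulated fibre once around $M_\phi$ using $O(t)$ Pachner moves.

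The framework is that of \cite{LP}, which builds on work of Rubinstein \cite{Rubinstein} and Stocking \cite{Stocking}. We cut along alternating normal and almost normal fibres. We then normalise the almost normal ones, crossing a whole component of Lackenby's parallelity bundle \cite{Lackenby} in a single step. This is done in Section~\ref{Sec:Normalising}. Each step changes the fibre in a disc or an annulus. Section~\ref{Sec:Pachner} bounds the cost of such a change, which for an annulus includes a twisting term.

We depart from \cite{LP} in two ways. First, the cost of crossing an annulus is controlled there by its width, and this forces a delicate choice of fibres. We take any maximal family of fibres and do not bound the widths. Instead, in Section~\ref{Sec:Triangulating}, we draw the long edges of our triangulations as shortest geodesics. Two such geodesics cross at most once, and this bounds the twisting.

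Second, we do not reduce to a spine of the fibre. The triangulations of our fibres may be enormous, but most of their triangles pass unchanged from one fibre to the next. So the genus never enters the count. Moreover, we return to exactly the triangulation that we started with, and so no hypothesis on $\phi$ is needed. The count is made in Section~\ref{Sec:Interpolating}. Baroni has also handled fibres of large genus by ignoring large parts of the parallelity bundle, for an algorithmic purpose \cite{Baroni}.

Section~\ref{Sec:Reducing} replaces enormous triangulations by small ones, using spanning trees. Section~\ref{Sec:Main} completes the proofs. Boundary is dealt with by doubling. This approach is considered in \cite[Section~1.4]{LP}, where it is obstructed by the pseudo-Anosov hypothesis.

\section{The Pachner graph}\label{Sec:Pachner}

Until Section~\ref{Sec:Main}, $S$ is closed and has genus $g\geq1$. Triangulations need not be simplicial complexes, and $|T|$ is the number of triangles of $T$. A \emph{flip} is a 2-2 move. All constants implied by $O(\cdot)$ are universal.

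\subsection{Circuits and layered triangulations}

\begin{definition}[Circuit]
A \emph{circuit} for $\phi$ of length $L\geq1$ consists of a homeomorphism $f$ isotopic to $\phi$ and triangulations $T_k$ of $S$, for $k\in\mathbb{Z}$, such that $T_{k+1}$ is obtained from $T_k$ by a Pachner move and $T_{k+L}=f(T_k)$.

The \emph{support} of a move is the open triangle or quadrilateral in which it takes place. The move \emph{removes} the simplices in its support and creates others, which we always regard as new. A simplex that is never removed is \emph{permanent}. The circuit is \emph{complete} if it has no permanent simplex. We let $\Lambda(\phi)$ be the least length of a complete circuit.
\end{definition}

Every non-trivial path in $\Pa(S)$ from $T$ to $\phi(T)$ gives a circuit. The map $f$ acts on the set of simplices of the circuit. Since each $T_k$ is finite, a permanent simplex has finite orbit and belongs to every $T_k$. Every other simplex is present for a finite interval of time, and so has infinite orbit.

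\begin{lemma}[Upper bounds on complexity]\label{Lem:Upper}
We have $\Delta(M_\phi)\leq\Lambda(\phi)$. Also, for every triangulation $T$ of $S$,
\[ \Delta(M_\phi)\leq 8|T|+d_{\Pa(S)}(T,\phi(T)). \]
\end{lemma}

\begin{proof}
Take a complete circuit. Choose continuous functions $b_k\colon S\to[0,\infty)$, positive exactly on the support of the $k$th move, with $b_{k+L}\circ f=b_k$. Define $u_k$ by $u_0=0$ and $u_{k+1}=u_k+b_k$. There is an $r$ such that the supports of any $r$ consecutive moves cover $S$. Hence $u_k\to\pm\infty$ uniformly as $k\to\pm\infty$.

Triangulate the graph of $u_k$ by $T_k$. These graphs divide $S\times\mathbb{R}$ into tetrahedra, one for each move. The map $(x,s)\mapsto(f(x),s+u_L(f(x)))$ takes the $k$th graph to the $(k+L)$th. The quotient by this map is $M_\phi$, triangulated with $L$ tetrahedra.

For the second bound, we follow \cite[Proposition~2.8]{LP}. Add a diagonal to each vertical square of $T\times I$, and cone each prism from its centre. Attach one tetrahedron to the top for each move, and glue the top to the bottom.
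\end{proof}

\subsection{Moves in discs and annuli}
In the next two lemmas, triangulations are taken up to isotopy fixing the boundary. The first uses the familiar method of flipping towards a cone. It applies equally to a polygon in $S$ whose interior is embedded but whose boundary is not.

\begin{lemma}[Retriangulating a disc]\label{Lem:Disc}
Let $T$ and $T'$ be triangulations of a disc that agree on its boundary. Then they are related by at most $3(|T|+|T'|)$ Pachner moves, during which every interior simplex of $T$ is removed.
\end{lemma}

\begin{proof}
It suffices to take $T$ to the cone on the boundary, with a new cone point, in $3|T|$ moves. Create a vertex $v$ by a 1-3 move. If some triangle has no corner at $v$, then flip an edge between such a triangle and one with a corner at $v$. After $|T|-1$ flips, every triangle has exactly one corner at $v$.

The edges disjoint from $v$ now form the boundary of the disc together with some trees, which have at most $(|T|+1)/2$ edges in total. Let $w$ be a leaf of one of these trees in the interior of the disc, and let $u$ be its neighbour in the tree. The two triangles at $w$ form a bigon between two edges from $v$ to $u$. Flip one of these edges. Then $w$ has valence three, and a 3-1 move removes it. Every triangle again has exactly one corner at $v$, and the trees have lost an edge. Repeating this, we reach the cone after at most $2|T|+1$ moves in all.
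\end{proof}

\begin{lemma}[Retriangulating an annulus]\label{Lem:Annulus}
Let $T$ and $T'$ be triangulations of an annulus that agree on its boundary. Let $p$ and $p'$ be edge paths in $T$ and $T'$, of total length $s$, with the same endpoints, one on each boundary component. Suppose that the loop formed by $p$ and $p'$ winds $w$ times around the annulus. Then $T$ and $T'$ are related by $O(|T|+|T'|+s+|w|)$ Pachner moves.
\end{lemma}

\begin{proof}
Let $q$ be a shortest edge path in $T$ between the boundary components. Cut along $q$ and apply Lemma~\ref{Lem:Disc}. After $O(|T|)$ moves, the triangulation contains a properly embedded arc $r$, made of three edges, with the same endpoints as $p$ and with interior disjoint from $q$. In the universal cover, each edge of $T$ lies between consecutive lifts of $q$. So the loop formed by $p$ and $r$ winds $O(s)$ times.

Now cut along $r$ and apply Lemma~\ref{Lem:Disc} again. After $O(|T|)$ further moves, we reach a triangulation $T(r)$ in which the two interior vertices of $r$ carry loops that cobound an essential annulus made of two triangles.

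Do the same for $T'$, using the same combinatorial pattern, to obtain $T(r')$. Then $T(r')$ is the image of $T(r)$ under a power of the Dehn twist, with exponent $O(s+|w|)$. Each Dehn twist is achieved by one flip in the annulus made of two triangles.
\end{proof}

\section{Normalising almost normal fibres}\label{Sec:Normalising}

\textbf{Road map:} We cut the mapping torus into product regions, and cut each region into pieces. We then move a fibre across each region by removing balls and solid tori that are unions of pieces. This section is purely topological; the counting comes later.

\subsection{Regions and pieces}
Fix a triangulation of $M=M_\phi$ with $t$ tetrahedra, and let $\calH$ be the dual handle structure. A 0-handle of $\calH$ meets the 1-handles in four discs and the 2-handles in six bands. These form a thickened copy of the complete graph $K_4$.

A \emph{fibre} is any surface in $M$ isotopic to $S\times\{0\}$. Disjoint fibres cut $M$ into copies of $S\times I$. A \emph{normal} surface meets the tetrahedra in triangles and squares. An \emph{almost normal} surface has in addition exactly one octagon, or exactly one pair of normal discs joined by a tube parallel to an edge. We view these surfaces in $\calH$, as in \cite[Section~4]{LP}.

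Let $F$ be a disjoint union of such surfaces. A \emph{tile} is a component of the intersection of $F$ with a handle of $\calH$. The tiles cut the handles into \emph{chambers}. A chamber that is the product region between two normally parallel discs is a \emph{parallelity handle}. A component of the cut-open manifold $M\cut F$ is \emph{trivial} if it consists of parallelity handles.

We use the following form of the theorem of Rubinstein and Stocking, which is proved in \cite[Theorems~4.23 and~4.25]{LP}.

\begin{theorem}[Almost normal fibres exist]\label{Thm:Stocking}
If $M$ is cut along a non-empty union of disjoint normal fibres, then each non-trivial component contains an almost normal fibre in its interior.
\end{theorem}

Consider families of disjoint normal fibres with no trivial complementary component. A normal fibre exists because $M$ is irreducible and the fibre is incompressible, and it forms such a family by itself. Each non-trivial component contains a 0-handle that is not a parallelity handle, and there are at most six of these in each tetrahedron. So we may fix a largest family $N_1,\dots,N_n$, and $1\leq n\leq 6t$.

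Choose an almost normal fibre in each complementary component. From now on, $F$ is the union of these $2n$ fibres. A \emph{region} is a component of $M\cut F$. Each region $R$ is a product, bounded by an almost normal fibre $A$ and a normal fibre $N$.

One chamber of $R$ is adjacent to the octagon or tubed tile of $A$. We choose a disc in this chamber. If the chamber contains the inside of the tube, take a meridian disc of the tube. Otherwise, take the edge compression disc, whose boundary is an arc in the tile together with a vertical arc in a 2-handle. Declare a neighbourhood of this disc to be the \emph{exceptional} 1-handle of $R$. Declare the rest of the chamber, which is one or two balls, to consist of 0-handles. Together with the other chambers, these form a handle structure on $R$. It has the following property.
\begin{itemize}
\item[$(*)$] If we disregard the exceptional 1-handle and any 2-handle running over it, then a 0-handle of $R$ meets each of the four discs and six bands of its tetrahedron in at most one component.
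\end{itemize}
Indeed, this holds for chambers cut out by normal discs. The 0-handles beside a tubed tile are copies of such chambers. Each 0-handle beside an octagon is a copy of the chamber between two parallel triangles.

\begin{definition}[Plates, blocks and pieces]
A \emph{plate} of $R$ is a component of the union of its parallelity handles. A \emph{block} is a handle of $R$ that is not a parallelity handle. A \emph{piece} is a plate or a block. A plate is \emph{coherent} if it meets both $A$ and $N$, and \emph{incoherent} otherwise.
\end{definition}

A plate $B$ is an $I$-bundle over a compact surface \cite[Lemma~5.3]{Lackenby}. Its horizontal boundary $\bdy_hB$ lies in $F$, and its vertical boundary $\bdy_vB$ lies on blocks. If a plate contains a handle, then it contains all incident handles of $R$ of higher index.

\subsection{Moving across a region}
Fix a region $R$, with boundary $A\cup N$ as above.

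\begin{definition}[Stage]
A \emph{stage} is a union $Z$ of pieces of $R$ such that:
\begin{enumerate}
\item $Z$ is homeomorphic to $S\times I$, with $N$ as one boundary component;
\item if $Z$ contains a handle, then it contains all incident handles of lower index, and all incident 3-handles.
\end{enumerate}
The other boundary component of $Z$ is its \emph{front}. The \emph{valence} of a 1-handle in $Z$ is the number of strips in which it meets the 2-handles of $Z$.
\end{definition}

For example, $R$ is a stage with front $A$.

\begin{lemma}[One step]\label{Lem:Step}
Suppose that a stage $Z$ has a 1-handle $h$ of valence at most one. Then there is a stage $Z'\subsetneq Z$ such that the closure $W$ of $Z-Z'$ has one of the following forms.
\begin{enumerate}
\item[(a)] $W$ is a ball, and the two fronts meet it in complementary discs of $\bdy W$.
\item[(b)] $W$ is a solid torus, and the two fronts meet it in complementary annuli of $\bdy W$ that are parallel through $W$. Moreover, $W$ contains $h$ and a plate $B=E\times I$, with $E$ planar and $\bdy_hB\subset A$. There are distinct components $c$ and $c'$ of $\bdy E$ such that $h$ meets $c\times I$ in a strip and $W\cap Z'=c'\times I$. The other components of $\bdy E$ are null-homotopic in $W$.
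\end{enumerate}
\end{lemma}

\begin{proof}
First, $h$ meets neither $N$ nor a 3-handle. If it did, it would meet it in a strip. The 2-handles on the two sides of this strip would also meet $N$ or that 3-handle, and so would lie in $Z$. Then $h$ would have valence at least two.

Since $Z\cong S\times I$, every properly embedded disc with boundary in the front cuts off a ball. If $h$ has valence zero, then its co-core is such a disc. Let $W$ be the union of $h$ and the ball cut off. This gives (a).

Suppose that $h$ has valence one. By the first paragraph, the incident 2-handle has both horizontal faces in $A$. So it lies in a plate $B$ with $\bdy_hB\subset A$. Let $E$ be the base of $B$. Then $h\cap B$ is the $I$-bundle over an arc $e$ in a component $c_0$ of $\bdy E$.

Let $\alpha$ be a proper arc in $E$ with both endpoints in the interior of $e$. The $I$-bundle over $\alpha$, together with two co-cores of $h$, is a properly embedded disc in $Z$ with boundary in the front. This disc separates $Z$, and so $\alpha$ separates $E$. As this holds for every such $\alpha$, the surface $E$ is planar. Hence $B=E\times I$.

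Let $c_1,\dots,c_r$ be the other components of $\bdy E$. Choose disjoint arcs $\alpha_1,\dots,\alpha_r$ as above, where $\alpha_j$ cuts off an annulus containing $c_j$. The resulting discs $D_1,\dots,D_r$ cut $Z$ into components $V_0,\dots,V_r$, where $V_j$ contains $c_j\times I$ for $j\geq1$. One of these, say $V_i$, contains $N$ and is a copy of $S\times I$. The others are balls.

For $j\geq 1$, the part of $h\cup B$ in $V_j$ is a collar on the annulus $c_j\times I$. The part in $V_0$ is a ball, attached to the rest of $V_0$ along a disc. This disc consists of $(c_0-e)\times I$ and the two ends of $h$. So deleting $h\cup B$ does not change the homeomorphism type of any $V_j$. Let $Z'$ be the closure of $V_i-(h\cup B)$.

Then $Z'$ is a component of the closure of $Z-(h\cup B)$, and so is a union of pieces. The set $h\cup B$ meets no 3-handle, and it is closed under passing to incident handles of $Z$ of higher index. Therefore $Z'$ is a stage.

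If $i=0$, then $W$ is cut off by a disc, and we have (a). If $i\geq1$, then $W$ is the union of the collar on $c_i\times I$ and the ball cut off by $D_i$. Each $c_j$ with $j\neq 0,i$ lies in this ball. So we have (b), with $c=c_0$ and $c'=c_i$.
\end{proof}

Apply Lemma~\ref{Lem:Step} for as long as possible. This gives stages
\[ R=Z_0\supset Z_1\supset\dots\supset Z_m, \]
where every 1-handle in $Z_m$ has valence at least two.

\begin{proposition}[The last stage is vertical]\label{Prop:Last}
The stage $Z_m$ contains no 3-handles. It has a product structure $N\times I$, extending the $I$-bundle structures on its plates, in which each handle is the product of a tile of $N$ with $I$.
\end{proposition}

\begin{proof}
The exceptional 1-handle is not in $Z_m$, and hence neither is any 2-handle running over it. By $(*)$, each 0-handle $Y$ of $Z_m$ meets the 1-handles and 2-handles of $Z_m$ in a thickened subgraph of $K_4$. This subgraph is non-empty, since $Z_m$ is connected and is not a ball. Its vertices have valence at least two. So it is a 3-cycle, a 4-cycle, $K_4$ minus an edge, or $K_4$. In each case, its complementary regions in $\bdy Y$ are discs, each bounded by an embedded cycle of length three or four. Therefore, pushing the front of $Z_m$ slightly into $Z_m$ gives a normal fibre $N'$.

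The fibre $N'$ divides a component of $M\cut(N_1\cup\dots\cup N_n)$ in two. By maximality of $n$, one of the two parts is trivial. We claim that it is not the part containing $A$. A parallelity handle contains no octagon. If $A$ is tubed, then compressing the tube gives a normal surface with a sphere component, as $A$ is incompressible. But a normal surface in a trivial component is transverse to the $I$-fibres, so it covers $S$ and is not a sphere. This proves the claim.

So the part between $N'$ and $N$ is trivial. Its chambers are the handles of $Z_m$, slightly shrunk. Thus $Z_m$ is an $I$-bundle in which every handle is vertical. It has two boundary components, and so is a product.
\end{proof}

\begin{corollary}[Incoherent plates are planar]\label{Cor:Planar}
The plates in $Z_m$ are exactly the coherent plates of $R$. The horizontal boundary of an incoherent plate is planar.
\end{corollary}

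\begin{proof}
A coherent plate meets $N$, and so lies in every stage. A plate in $Z_m$ has one horizontal boundary component in $N$ and the other in $F-N$, and so is coherent. An incoherent plate therefore lies in one of the sets $W$ of Lemma~\ref{Lem:Step}. Its horizontal boundary lies in the disc or annulus where $W$ meets the old front.
\end{proof}

\section{Triangulating the boundaries of the pieces}\label{Sec:Triangulating}

\textbf{Road map:} Let $X$ be the union of the boundaries of all the pieces of all the regions. It contains $F$ and every front. We now triangulate $X$. The two ends of a coherent plate will match, the other pieces will have $O(t)$ triangles in total, and there will be little twisting in case (b) of Lemma~\ref{Lem:Step}.

\subsection{A metric and a cell structure}
We give $F$ a smooth Riemannian metric in which each arc between two tiles is a geodesic of length one. A tile in a 2-handle is a disc with smooth geodesic boundary. A tile in a 1-handle is a Euclidean square. A tile in a 0-handle has right angles at its corners. Each tile is flat within distance $1/10$ of its boundary, and its metric depends only on its normal type. The angles at a corner are $\pi$, $\pi/2$ and $\pi/2$, so these metrics fit together smoothly.

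We choose the product structures on the parallelity handles, in decreasing order of index, so that they induce isometries between tiles. Then \emph{every plate, coherent or not, identifies its two horizontal boundary components isometrically}.

Give $X$ the cell structure whose 2-cells are the tiles, together with the components of intersection between pairs of handles in different pieces of the same region. We make two adjustments. Each arc between two tiles is divided into three equal edges, and the exceptional 1-handles are attached along middle thirds. Each octagon or tubed tile is divided into $O(1)$ discs by the two exceptional 1-handles that meet it.

The blocks have $O(t)$ edges in total, counted once for each block that contains them. To see this, note that the discs of $F$ in a handle of $\calH$ fall into boundedly many normal types, apart from the $n\leq 6t$ octagons and tubed tiles. So there are $O(t)$ blocks of index $0$ or $1$, and each has $O(1)$ edges. A handle of $\calH$ of index $2$ or $3$ contains at most two blocks. Each has $O(1)$ edges for each time that the handle meets a 0-handle of $\calH$.

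\subsection{Stacks and patches}
Transversely orient $F$ using the fibration. If a parallelity handle lies in a coherent plate, then its two tiles are oriented in the same direction, and we call them \emph{consecutive}. A \emph{stack} is a maximal sequence of consecutive tiles, possibly a single tile. A stack moves monotonically through a single handle of $\calH$. So it is finite, and has two ends.

A tile is \emph{exposed} if at least one of the two adjacent chambers is not a parallelity handle. It is \emph{marked} if its stack contains an exposed tile. A \emph{patch} is a component of the union of the unmarked tiles. It is a subsurface of $F$.

An unmarked tile has parallelity handles on both sides. So each side of a patch lies against a single plate. A coherent plate preserves the set of marked tiles, and so carries patches isometrically onto patches. Thus the patches are arranged in sequences. These are finite, because stacks are finite. The last patch in a sequence lies against an incoherent plate. By Corollary~\ref{Cor:Planar}, every patch is planar.

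We will cut the patches into discs along shortest arcs, as in computational topology; compare \cite{EW}. The point of the next lemma is that the arcs remain shortest in any larger planar surface.

\begin{lemma}[Shortest arcs]\label{Lem:Arcs}
Let $Q$ be a compact connected planar Riemannian surface with $b\geq 1$ piecewise geodesic boundary components. Then $Q$ can be cut into a disc along $b-1$ proper geodesic arcs, with disjoint interiors, that have the following property. Whenever $Q$ is a subsurface of a compact connected planar Riemannian surface $E$, each arc is a shortest path in $E$ between its endpoints.
\end{lemma}

\begin{proof}
Let $Q^*$ be the length space obtained by collapsing each component of $\bdy Q$ to a point, which we call a node. Choose one node as the root. For each other node $v$, choose a shortest path from the root to $v$. Let $a_v$ be its final segment, from the preceding node to $v$.

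Suppose that $a_v$ and $a_{v'}$ share an interior point $x$. Following one path up to $x$ and then the other gives a shortest path, which must be smooth at $x$. So the two geodesics agree from $x$ onwards, and $v=v'$. Thus the arcs have disjoint interiors. Each joins a node to one that is closer to the root, so they form a tree on the nodes. As $Q$ is planar, they cut it into a disc.

Since $E$ is planar, each component of $E-Q$ abuts just one component of $\bdy Q$. So the quotient map $Q\to Q^*$ extends to a map $E\to Q^*$ that does not increase lengths. Each $a_v$ is a shortest path in $Q^*$, and hence in $E$.
\end{proof}

Choose such arcs in one patch from each sequence, and carry them to the other patches using the coherent plates. Slide their endpoints along edges of the boundary of the patch to vertices, keeping their interiors disjoint. Erase the cell structure in the interior of each patch, and replace it by these arcs and a single 2-cell. Finally, cone every 2-cell of $X$ from an interior point. All of this is done compatibly with the coherent plates.

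We have now triangulated $X$. The boundary of each piece is a subcomplex, and hence so is each front. Each coherent plate induces an isomorphism between the triangulations of its two ends. For a piece $P$, let $|P|$ be the number of triangles in $\bdy P$.

\begin{lemma}[Total size]\label{Lem:Size}
The sum of $|P|$, over all blocks and incoherent plates $P$, is $O(t)$.
\end{lemma}

\begin{proof}
The 2-cells on the blocks were not changed before coning, so they contribute $O(t)$. They include the exposed tiles and the vertical boundaries of all the plates.

A marked tile in the horizontal boundary of an incoherent plate is at an end of its stack. The stack has two ends, its tiles are isomorphic, and one of them is exposed. So these marked tiles contribute $O(t)$.

Finally, let $Q$ be a patch in $\bdy_hB$, where $B$ is incoherent. If $\bdy Q$ has $s$ edges, then $Q$ has fewer than $s$ arcs, and so at most $3s$ triangles. Each edge of $\bdy Q$ lies in $\bdy_vB$ or in a marked tile of $\bdy_hB$. So the patches also contribute $O(t)$.
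\end{proof}

\subsection{The bound on twisting}

\begin{lemma}[Bounded twisting]\label{Lem:Twist}
In case (b) of Lemma~\ref{Lem:Step}, the two annuli in $\bdy W$ contain edge paths $p$ and $p'$ as in Lemma~\ref{Lem:Annulus}, with $s+|w|=O(|B|)$. Here the annuli are identified by an isotopy across $W$.
\end{lemma}

\begin{proof}
Let $x\in c$ be an endpoint of the arc over which $h$ meets $B$. Let $x'\in c'$ be a corner of a tile, and let $p'$ be the edge $x'\times I$.

For $j=0,1$, the surface $E\times\{j\}$ has a cell structure, as it was just before coning. Choose an embedded edge path in it from $(x,j)$ to $(x',j)$, and let $p_j$ be the projection of this path to $E$. Let $p$ run backwards along $p_0\times\{0\}$, then around the boundary of an end of $h$ from $(x,0)$ to $(x,1)$, and then along $p_1\times\{1\}$. This is an edge path in the old front, of length $O(|B|)$. Its middle part is homotopic in $h$ to $x\times I$. So the loop formed by $p$ and $p'$ is homotopic in $W$ to the loop formed by $p_0$ and $p_1$.

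Let $\widehat E$ be the annulus obtained from $E$ by capping off the boundary components other than $c$ and $c'$. These are null-homotopic in $W$, and $c'$ generates $\pi_1(W)$. So $w$ is the winding number in $\widehat E$ of the loop formed by $p_0$ and $p_1$.

The metrics that $E$ inherits from $E\times\{0\}$ and $E\times\{1\}$ are equal. Let $\beta$ be a shortest path in $E$ from $c$ to $c'$. It is a properly embedded spanning arc of $\widehat E$. Undoing the slides, we may homotope $p_j$ in $E$, relative to its endpoints, to a concatenation of $O(|B|)$ paths of two kinds:
\begin{enumerate}
\item segments of length at most $1/30$ in the arcs between tiles;
\item geodesic arcs from Lemma~\ref{Lem:Arcs}, in the patches of $E\times\{j\}$.
\end{enumerate}

A segment of the first kind is the unique shortest path between any two of its points, because the metric is flat nearby. So its intersection with $\beta$ is connected or empty.

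An arc $a$ of the second kind is a shortest path in $E$, by Lemma~\ref{Lem:Arcs}. Its interior lies in the interior of $E$. Suppose that $\beta$ passes through two interior points of $a$. Replacing the part of $\beta$ between them by the corresponding part of $a$ gives another shortest path, which must be smooth at these points. So $\beta$ and $a$ coincide between them. Thus $\beta\cap a$ has at most three components.

Hence, after the homotopy, each $p_j$ meets $\beta$ in $O(|B|)$ points and subpaths. The lifts of $\beta$ cut the universal cover of $\widehat E$ into fundamental domains, and a lift of $p_j$ visits only $O(|B|)$ of them. Therefore $|w|=O(|B|)$.
\end{proof}

\section{Interpolating triangulations}\label{Sec:Interpolating}

\textbf{Road map:} Every front is now triangulated, and we know the cost of each step. We add up these costs, first within one region and then around the whole manifold.

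\medskip
For a region $R$, let $t_R$ be the sum of $|P|$ over its blocks and incoherent plates.

\begin{proposition}[Crossing a region]\label{Prop:Region}
Let $R$ be a region with boundary $A\cup N$. There is a homeomorphism $A\to N$ that is homotopic in $R$ to the inclusion of $A$, and that agrees with the identifications given by the coherent plates. It may be chosen so that, under it, the triangulations of $A$ and $N$ are related by $O(t_R)$ Pachner moves. Only simplices in the coherent plates survive these moves.
\end{proposition}

\begin{proof}
Consider the step from $Z_i$ to $Z_{i+1}$, which removes a ball or solid torus $W$. Identify the two fronts by an isotopy across $W$. By Corollary~\ref{Cor:Planar}, $W$ is a union of blocks and incoherent plates. Let $t_W$ be the sum of $|P|$ over these pieces. Then $\bdy W$ has at most $t_W$ triangles. So the two fronts are related by $O(t_W)$ moves, by Lemma~\ref{Lem:Disc} in case (a), and by Lemmas~\ref{Lem:Annulus} and~\ref{Lem:Twist} in case (b). No piece is removed twice. Hence $O(t_R)$ moves take $A$ to the front $\Sigma$ of $Z_m$.

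Identify $\Sigma$ with $N$ using the product structure of Proposition~\ref{Prop:Last}. This matches the triangulations over the coherent plates. A block of index $2$ meets a 3-handle, so the other pieces of $Z_m$ are blocks of index $0$ or $1$. Each meets $\Sigma$ and $N$ in corresponding discs, with $O(1)$ triangles.

Where two of these blocks meet, their discs share an arc with endpoints in the coherent plates. The arc may be subdivided differently in $\Sigma$ and in $N$. In both surfaces, apply Lemma~\ref{Lem:Disc} to the two discs glued along this arc, so as to make the arc into a single new edge. Each disc has at most four such arcs, so this costs $O(1)$ moves per block. The triangulations now agree on the boundary of each disc, and we apply Lemma~\ref{Lem:Disc} to each disc once more. In the process, every simplex of $\Sigma$ outside the coherent plates is removed.
\end{proof}

The following is our main technical result.

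\begin{theorem}[Short complete circuit]\label{Thm:Circuit}
If $M_\phi$ has a triangulation with $t$ tetrahedra, then $\phi$ has a complete circuit of length $O(t)$.
\end{theorem}

\begin{proof}
Start at $N_1$ and cross the $2n$ regions in order, using Proposition~\ref{Prop:Region} alternately backwards and forwards. By Lemma~\ref{Lem:Size}, this takes $O(t)$ moves. We end at $N_1$, with its original triangulation. The composition of the homeomorphisms is homotopic, and hence isotopic, to the monodromy. So we have a circuit for $\phi$.

Suppose that it has a permanent simplex. A point of this simplex is then carried from each fibre to the next by a coherent plate, indefinitely. At each fibre, consider the tile of highest index containing the point. This tile lies in both adjacent plates, since plates are closed under passing to incident handles of higher index. So these tiles form an infinite stack, which is impossible.
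\end{proof}

\section{Reducing the number of vertices}\label{Sec:Reducing}

\textbf{Road map:} The triangulations in a short circuit may have very many vertices. To discard most of them, we choose a spanning tree in each $T_k$. The trees must vary slowly and must also be periodic. Greedy trees achieve both, provided that no edge is permanent. For the use of spanning trees to track a changing graph on a surface, compare \cite{Eppstein}.

\begin{lemma}[Periodic spanning trees]\label{Lem:Trees}
Suppose that a circuit of length $L$ has no permanent edge. Then there are spanning trees $\tau_k$ of the 1-skeleta of the $T_k$ such that $\tau_{k+L}=f(\tau_k)$, and such that $\tau_k$ and $\tau_{k+1}$ differ in $O(1)$ edges. The same holds for the dual graphs.
\end{lemma}

\begin{proof}
The powers of $f$ give a free action of $\mathbb{Z}$ on the edges of the circuit. So these edges have an invariant total order: order the orbits arbitrarily, and order each orbit like $\mathbb{Z}$. Let $\tau_k$ be the greedy tree, formed by running through the edges of $T_k$ in order and keeping those that create no cycle. Then $\tau_{k+L}=f(\tau_k)$.

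Deleting a non-separating edge of a graph, or contracting an edge that is not a loop, changes its greedy tree in at most one other edge. The graphs at times $k$ and $k+1$ become equal after at most three such operations, applied to the edges in the support of the move. This is true both for the 1-skeleta and for their duals.
\end{proof}

\subsection{One-vertex triangulations}

\begin{proposition}[Translation length in $\Tr(S)$]\label{Prop:Flip}
If $\phi$ has a circuit of length $L$ with no permanent edge, then $\ell_{\Tr(S)}(\phi)=O(gL)$.
\end{proposition}

\begin{proof}
Let $\tau$ be a spanning tree of the 1-skeleton of a triangulation $T$. Let $\Gamma(T,\tau)$ be the dual graph with the edges dual to $\tau$ deleted. Its complement is a disc. \emph{Prune} it, by repeatedly deleting vertices of valence one with their edges, and then erasing vertices of valence two. The result is a trivalent spine, dual to a 1-vertex triangulation $\sigma(T,\tau)$.

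We claim that exchanging one edge of $\tau$ changes $\sigma(T,\tau)$ by $O(g)$ flips. This is the edge swap argument of \cite[Lemma~8.3]{LP}. Let $\tau'$ be the new tree, and let $\Gamma_0=\Gamma(T,\tau)\cap\Gamma(T,\tau')$. The complement of $\Gamma_0$ is an annulus. If the annulus is inessential, then one component of $\Gamma_0$ is a tree, and both spines are obtained by pruning the other component. Otherwise, prune $\Gamma_0$ to a graph with $O(g)$ vertices. The two spines are obtained from it by adding spanning arcs of the annulus, and these arcs can be made disjoint. Slide one arc to the other. Its endpoints pass $O(g)$ vertices, and each passage is dual to a flip. This proves the claim.

Say that spanning trees $\tau$ in $T_k$ and $\tau'$ in $T_{k+1}$ are \emph{matched} if either the move is a flip and $\tau=\tau'$, or the move is not a flip and the trees differ by a single edge to the extra vertex. In the first case, $\Gamma(T_k,\tau)$ and $\Gamma(T_{k+1},\tau')$ agree after one edge of each is contracted, and so $\sigma$ changes by at most one flip. In the second case, the two graphs agree after pruning.

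Take the trees $\tau_k$ of Lemma~\ref{Lem:Trees}. For each $k$, there are matched trees within $O(1)$ exchanges of $\tau_k$ and $\tau_{k+1}$. So $O(gL)$ flips take $\sigma(T_0,\tau_0)$ to $\sigma(T_L,\tau_L)=f(\sigma(T_0,\tau_0))$.
\end{proof}

\subsection{Small triangulations}
In this subsection, let $\lambda=\ell_{\Pa(S)}(\phi)+g$.

\begin{lemma}[Removing permanent edges]\label{Lem:Permanent}
There is a circuit for $\phi$ of length $O(\lambda)$ with no permanent edge.
\end{lemma}

\begin{proof}
Take a path realising $\ell_{\Pa(S)}(\phi)$, and insert a 1-3 move and its inverse. This gives a circuit of length $O(\lambda)$ in which some triangle of $T_0$ is not permanent. Each move creates at most three triangles, so the non-permanent triangles form $O(\lambda)$ orbits.

Glue the permanent triangles along their common edges, to form a compact surface $J$. Every component of $J$ has non-empty boundary. We may take $f$ to be affine on simplices, so that it acts on $J$ with finite order. Each edge of $\bdy J$ is a side of a non-permanent triangle. So the quotient surface $J/f$ has $O(\lambda)$ boundary edges, and hence $O(\lambda)$ components.

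The total genus of $J$ is at most $g$, and so the same is true of $J/f$. By the Riemann--Hurwitz formula, the quotient of a surface of genus $g'$ by a finite group of orientation-preserving homeomorphisms has $O(g'+1)$ branch points. So $J/f$ has $O(\lambda)$ branch points. It can therefore be triangulated with $O(\lambda)$ triangles, keeping its boundary edges, and with the branch points among the vertices. Lift this triangulation to $J$ and substitute it into every $T_k$. This does not affect the moves.

The circuit now has $O(\lambda)$ orbits of triangles, and hence of edges. Choose one edge from each orbit of permanent edges. For each, insert four moves into the period: a 1-3 move in an adjacent triangle, a flip of the edge, and the inverses of these. In the new circuit, no edge is permanent.
\end{proof}

\begin{proposition}[Small triangulation with small displacement]\label{Prop:Small}
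There is a triangulation $T$ of $S$ with $|T|+d_{\Pa(S)}(T,\phi(T))=O(\lambda)$.
\end{proposition}

\begin{proof}
Take the circuit of Lemma~\ref{Lem:Permanent}, of length $L=O(\lambda)$. Apply Lemma~\ref{Lem:Trees} to the dual graphs. Let $K_k$ be the union of the edges of $T_k$ that do not cross the dual tree. Then $S-K_k$ is a disc, and $K_L=f(K_0)$.

Let $P$ be the union of the closed triangles of $T_0$ that are removed by the first $L$ moves. Let $G$ be the subgraph of $T_0$ consisting of $K_0$, the edges of $P$, and those edges of $K_L$ that were already present in $T_0$. All but $O(L)$ of its edges lie in $K_0$. So $G$ has $O(L)$ complementary regions. They are discs, and they include the triangles of $P$.

Prune $G$, but do not delete or erase any vertex of $P$. Apart from the $O(L)$ vertices of $P$, all vertices then have valence at least three. By Euler's formula, the resulting cell structure has $O(\lambda)$ edges. Cone off its 2-cells outside $P$, and call the result $T$. Then $|T|=O(\lambda)$. The first $L$ moves take place within $P$. So they can be applied to $T$, giving a triangulation $T'$ with $|T'|=O(\lambda)$.

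Let $K$ be the result of pruning $K_L$. It lies in the 1-skeleton of $f(T)$, since $K_0\subset G$. It also lies in the 1-skeleton of $T'$. Indeed, each edge of $K_L$ either lies in $G$ or is created by one of the moves, and the edges deleted from $G$ form hanging trees that the moves do not touch.

An edge can be subdivided by a 1-3 move followed by a flip. So after $O(\lambda)$ moves and an isotopy, $T'$ and $f(T)$ agree along $K$. As $S-K$ is a disc, Lemma~\ref{Lem:Disc} relates them by $O(\lambda)$ further moves.
\end{proof}

\section{Proofs of the main theorems}\label{Sec:Main}

\begin{proof}[Proof of Theorem~\ref{Thm:Universal}]
Part (1) follows from Theorem~\ref{Thm:Circuit} and Lemma~\ref{Lem:Upper}. The lower bound in (2) follows from (1), since $\ell_{\Pa(S)}(\phi)\leq\Lambda(\phi)$. The upper bound in (2) follows from Proposition~\ref{Prop:Small} and Lemma~\ref{Lem:Upper}. The lower bound in (3) follows from (1) and Proposition~\ref{Prop:Flip}. The upper bound in (3) follows from Lemma~\ref{Lem:Upper}, because a 1-vertex triangulation has $4g-2$ triangles.
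\end{proof}

From now on, $S$ is as in Theorem~\ref{Thm:General}. We write $a\preceq b$ if $a\leq K(b+1)$ for a constant $K$ depending only on $S$.

The comparison between translation length and stable translation length in \cite{LP} uses train tracks, and is limited to pseudo-Anosovs. We use barycentres instead, as Abbott, Hagen, Petyt and Zalloum do in \cite{AHPZ}. The next lemma is not new.

\begin{lemma}[Stable translation length]\label{Lem:Stable}
For all $\phi\in\MCG(S)$, we have $\ell_{\MCG(S)}(\phi)\preceq\overline{\ell}_{\MCG(S)}(\phi)$.
\end{lemma}

\begin{proof}
By a theorem of Haettel, Hoda and Petyt \cite{HHP}, $\MCG(S)$ acts properly and coboundedly by isometries on an injective metric space $Y$. An orbit map is an equivariant quasi-isometry, so it suffices to show that $\ell_Y(\phi)\leq\overline{\ell}_Y(\phi)$.

By \cite[Proposition~3.8]{Lang} and \cite[Theorem~6.1]{Descombes}, there are barycentre maps $Y^n\to Y$ that are symmetric, equivariant under isometries, and $(1/n)$-Lipschitz in each variable. Let $z$ be the barycentre of $y,\phi y,\dots,\phi^{n-1}y$. Then $\phi z$ is the barycentre of the same points with $y$ replaced by $\phi^ny$. So $d(z,\phi z)\leq d(y,\phi^ny)/n$. Now let $n\to\infty$.
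\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:General}]
Quantities (2) and (3) are comparable by the \v{S}varc--Milnor lemma. Quantities (3) and (4) are comparable by Lemma~\ref{Lem:Stable} and the inequality $\overline{\ell}\leq\ell$. Since $\Delta(M_\phi)\geq1$, it remains to show that
\[ \overline{\ell}_{\MCG(S)}(\phi)\preceq\Delta(M_\phi)\preceq\ell_{\MCG(S)}(\phi). \]

For the second inequality, fix a triangulation $T$ of $S$. For $s$ equal to a generator, its inverse, or the identity, fix a triangulation of $S\times I$ that restricts to $T$ and $s(T)$ at the two ends. Some conjugate of $\phi$ is a word of length $\ell_{\MCG(S)}(\phi)$. Stacking the corresponding triangulations gives a triangulation of $M_\phi$ of the required size.

When $S$ is closed, the first inequality follows from Theorem~\ref{Thm:Universal}(3), since $\Tr(S)$ is equivariantly quasi-isometric to $\MCG(S)$ \cite[Proposition~2.7]{LP}.

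Suppose that $S$ has boundary. Let $DS$ be its double, and let $D\phi$ be the doubled homeomorphism. The double of $M_\phi$ is $M_{D\phi}$, so the closed case gives
\[ \overline{\ell}_{\MCG(DS)}(D\phi)\preceq\Delta(M_{D\phi})\leq2\Delta(M_\phi). \]
We now use the distance formula of Masur and Minsky \cite[Theorem~6.12]{MM}. Up to bounded multiplicative and additive error, it expresses the word length $|\psi|$ as the sum of the subsurface projection distances between a fixed marking and its image under $\psi$, where only terms above a sufficiently large threshold are counted. Choose the marking of $DS$ to contain $\bdy S$ and to extend the marking of $S$. Then each term in the sum for $\psi\in\MCG(S)$ also appears, up to a bounded error, in the sum for $D\psi$. So $|\psi|\preceq|D\psi|$. Taking $\psi=\phi^n$ and letting $n\to\infty$ gives $\overline{\ell}_{\MCG(S)}(\phi)\preceq\overline{\ell}_{\MCG(DS)}(D\phi)$. This proves the first inequality.

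Finally, every element of infinite order has positive stable translation length, by a theorem of Farb, Lubotzky and Minsky \cite{FLM}. By Lemma~\ref{Lem:Stable}, only finitely many conjugacy classes have stable translation length at most one. So the stable translation lengths of the elements of infinite order have a positive lower bound depending only on $S$. The same then holds for their translation lengths in $\MCG(S)$ and in the thick part of Teichm\"uller space. Hence, for these elements, the summands $1$ may be omitted.
\end{proof}

\end{document}
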